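\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\dih}{\mathrm{dih}}
\newcommand{\tc}{\tilde c}
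\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}

\title[Nielsen orbits over all finite fields]{Power sums, Jacobi sums and the Nielsen orbits on generalized Markoff surfaces over all finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the orbits of $\SL_2(\bZ)$ on the solutions of $x^2+y^2+z^2-xyz=\tau+2$ over $\overline{\bF}_p$, for every prime $p$ and every $\tau\ne2$. A solution is the character of an irreducible pair of matrices, and two solutions share an orbit exactly when the pairs generate isomorphic subgroups of $\PGL_2$. This proves the classification conjectures of McCullough--Wanderley for $\SL_2(\bF_q)$, for every prime power $q$. It also replaces Chen's lower bound $p$, for the degree of a component of the Hurwitz curve of $\PSL_2(\bF_p)$-covers of elliptic curves, by the exact value $p^2/4+O(p)$.

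The proof studies power sums of an orbit along the conics $x=\mathrm{const}$. A residue formula expresses them through the distribution of $x$ on the orbit. It follows that every component of the Hurwitz curve is defined over a cyclotomic field. The Galois action on the cusps, which is given by Jacobi sums, then forces enough power sums to vanish.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{\texorpdfstring{$G$}{G}-structures}

Let $\Pi=\langle\alpha,\beta\rangle$ be the fundamental group of a once-punctured elliptic curve, and let $\Gamma=\Out^+(\Pi)\cong\SL_2(\bZ)$ be the mapping class group. For a finite group $G$, an \emph{absolute $G$-structure} is a surjection $\Pi\to G$ up to $\Aut(G)$. Elliptic curves with such a structure form a curve $M(G)^\abs$, finite over the $j$-line. Its components over $\Qbar$ correspond to the $\Gamma$-orbits of structures \cite[\S2]{Che24}. We write $d_X$ for the degree of a component $X$.

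Let $q$ be a power of a prime $p$, and let $G$ be $\SL_2(\bF_q)$ or $\PSL_2(\bF_q)$. The trace $\tau$ of the image of $[\alpha,\beta]$, computed in $\SL_2(\bF_q)$, is defined up to conjugacy over $\bF_p$ and is constant on components. Using stable reduction, Chen recently proved that $d_X\ge p$ for every component of $M(\PSL_2(\bF_p))^\abs$ \cite[Theorem~1.1]{Che26}. We find all the components, for every $q$.

\begin{theorem}[Components and their degrees]\label{thm:components}
Let $q$ be any prime power and let $G$ be $\SL_2(\bF_q)$ or $\PSL_2(\bF_q)$. Two points of $M(G)^\abs_{\Qbar}$ lie on the same component if and only if their traces $\tau$ are conjugate over $\bF_p$.

In particular, for $p\ge5$ a component $X$ of $M(\PSL_2(\bF_p))^\abs_{\Qbar}$ with trace $\tau$ satisfies
\[
 4d_X=p^2+\Bigl(\frac{\tau-2}p\Bigr)\Bigl(3+\Bigl(\frac{\tau+2}p\Bigr)\Bigr)p+1-E(p,\tau),
\]
where $E(p,\tau)\le114$ is the number of solutions of \eqref{eq:surface} in $\bF_p^3$ that do not come from generating pairs. Thus $d_X\ge(p^2-4p-113)/4$.
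\end{theorem}

\subsection{Generalized Markoff equations}

For $A,B\in\SL_2$ with $\tr[A,B]=\tau$, the triple $(x,y,z)=(\tr A,\tr B,\tr AB)$ lies on the surface
\begin{equation}\label{eq:surface}
 \bX_\tau\colon\quad x^2+y^2+z^2-xyz=\tau+2 .
\end{equation}
The value $\tau=2$ corresponds to reducible pairs. For $\tau\ne2$, the points of $\bX_\tau(\bF_q)$ are the $\GL_2(\bF_q)$-conjugacy classes of pairs in $\SL_2(\bF_q)$ with commutator trace $\tau$ \cite[Theorem~5.2.10]{Che24}. For a point $P$, let $G_P$ be the finite subgroup of $\PGL_2(\overline{\bF}_p)$ generated by such a pair. Theorem~\ref{thm:components} is a consequence of the following statement.

\begin{theorem}[Orbits]\label{thm:orbits}
Let $p$ be any prime and let $\tau\in\overline{\bF}_p\setminus\{2\}$. Two points $P,P'\in\bX_\tau(\overline{\bF}_p)$ lie in the same $\SL_2(\bZ)$-orbit if and only if $G_P\cong G_{P'}$.
\end{theorem}

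This settles the conjectures of McCullough and Wanderley \cite{MW13}.

\begin{corollary}[See \S\ref{sec:collation}]\label{cor:MW}
The following hold for every prime power $q$.
\begin{enumerate}
\item \emph{($Q$-classification.)} The trace triples of the generating pairs of $\SL_2(\bF_q)$ with a given commutator trace lie in one $\SL_2(\bZ)$-orbit.
\item \emph{($T$-classification.)} Two generating pairs of $\SL_2(\bF_q)$ are related by Nielsen moves and an automorphism of $\SL_2(\bF_q)$ if and only if their commutator traces are conjugate over $\bF_p$.
\item \emph{(Classification.)} Two generating pairs $(A,B)$, $(A',B')$ of $\SL_2(\bF_q)$ are Nielsen equivalent if and only if $[A',B']$ is conjugate to $[A,B]^{\pm1}$ in $\SL_2(\bF_q)$.
\end{enumerate}
\end{corollary}

Part (c) is deduced from (a) by a theorem of Martin \cite[Theorem~1.5]{Mar25}, whose proof includes a finite computer check. Nothing else in this paper depends on machine computation.

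\subsection{Earlier work and the Markoff case}

McCullough and Wanderley verified their conjectures for $q\le101$, and proved them when $q-1$ and $(q+1)/3$ are both prime. Later work on transitivity has concentrated on $q=p$.

For $\tau=-2$, transitivity for large $p$ is due to Bourgain, Gamburd and Sarnak \cite{BGS} together with Chen \cite{Che24}. Jabara \cite{Jab26} has recently extended it to all $p\ge5$ with computer assistance, proving Baragar's conjecture. Theorem~\ref{thm:orbits} contains another proof of this case.

For general $\tau$, Martin \cite{Mar25} treated the primes with $24504480\nmid p^2-1$. Chen \cite{Che26} treated all large primes, by combining his degree bound with the large orbit of Kingsbury-Neuschotz \cite{KN26}. Jiang \cite{Jia26} made the threshold explicit; it is $10^{180}$ in the version quoted in \cite{Jab26}. We use none of these transitivity results.

\subsection{Strategy of the proof of Theorem~\ref{thm:orbits}}

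We linearize the problem by studying \emph{weights}, that is, finitely supported $\Gamma$-invariant functions $\bX_\tau(\overline{\bF}_p)\to\bF_p$. The conic $x=\zeta+\zeta^{-1}$ has a coordinate $u$ which the Dehn twist multiplies by $\zeta$. Let $m_j(\zeta)$ be the weighted sum of $u^j$ over this conic. The \emph{level} of a weight is the least $j\ge1$ for which some $m_j(\zeta)$ is nonzero. There are four steps.

\begin{enumerate}[label=(\arabic*)]
\item \emph{A residue formula} (\S\ref{sec:residue}). A weight is determined by its sums over the fibers of $x$. Moreover $m_j(\zeta)$ is the residue of a differential with denominator $\lambda^j-1$ that is built from these sums. The poles must be simple, which is a strong condition when $p\mid j$.
\item \emph{The Galois action on cusps} (\S\ref{sec:galois}). The group $\Gal(\Qbar/\bQ)$ acts on $x$ through the cyclotomic character. By (1), each orbit is therefore fixed by the absolute Galois group of a cyclotomic field. That group multiplies $u$ by Jacobi sums, so $m_j(\zeta)\ne0$ imposes a congruence on $j$.
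\item \emph{The possible levels} (\S\ref{sec:levels}). By (1) and (2), a level is $Q-1$ or $2(Q-1)$, where $\bF_Q$ contains $\tau$, or one of a few integers at most $10$.
\item \emph{Comparison} (\S\ref{sec:collation}). Each of these levels is attained by a weight that depends only on $G_P$. Subtracting such weights raises the level until nothing is left.
\end{enumerate}

The idea of summing polynomials over an orbit and reducing them to one variable is Martin's \cite{Mar25}. He controls the resulting linear systems by rank computations, and the residue formula replaces these. Chen \cite{Che26} introduced the strategy of degenerating to a three-point cover and varying the place above $p$. The nonzero digits in Proposition~\ref{prop:jacobi} are the counterpart of his indefinite places. Jacobi sums in Galois actions on fundamental groups go back to Ihara \cite{Iha86} and Anderson \cite{And89}, and the quotient \eqref{eq:gauss} is an analogue of the Gamma factor in Jimbo's formula for Painlev\'e~VI \cite{Jim82}.

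\subsection{Organization and conventions}

In \S\ref{sec:weights} we define weights and list the standard ones. The four steps occupy \S\S\ref{sec:residue}--\ref{sec:collation}.

Throughout, $k=\overline{\bF}_p$, $\tau\in k\setminus\{2\}$ and $\bX=\bX_\tau(k)$. We put
\[
 \epsilon=\tau-2\ne0,\qquad\kappa=\tau+2,\qquad\tau=\xi+\xi^{-1},
\]
and $e$ is the order of $\xi\in k^\times$. Thus $e\ge2$, with equality exactly when $\kappa=0$. The letter $Q$ denotes a power of $p$. We write $\mu_j^\circ$ for the set of $\zeta\in k\setminus\{\pm1\}$ with $\zeta^j=1$, and $D_n$ for the polynomial with $D_n(\lambda+\lambda^{-1})=\lambda^n+\lambda^{-n}$. For real $t$, $\langle t\rangle\in[0,1)$ is its fractional part and $\|t\|$ its distance to $\bZ$.

\section{Weights and power sums}\label{sec:weights}

\subsection{Coordinates on the fibers}\label{ss:coords}

Let $\cA$ be the coordinate ring of $\bX_\tau$. The action of $\Gamma$ is generated by the cyclic permutation of $x,y,z$ and the twist $T(x,y,z)=(x,z,xz-y)$. It includes the map $(x,y,z)\mapsto(y,x,xy-z)$. As in \cite{BGS}, away from $x=\pm2$ we write
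\begin{equation}\label{eq:coords}
 x=\lambda+\lambda^{-1},\quad y=u+v,\quad z=\lambda u+\lambda^{-1}v,\qquad
 uv=R:=1-\frac{\epsilon}{(\lambda-\lambda^{-1})^2}.
\end{equation}
If $A=\operatorname{diag}(\lambda,\lambda^{-1})$, then $u$ and $v$ are the diagonal entries of $B$. The twist sends $(u,v)$ to $(\lambda u,\lambda^{-1}v)$, and inverting $\lambda$ exchanges $u$ and $v$.

As a function of $\lambda$, $R$ has degree four, with double poles at $\pm1$ when $p$ is odd. We have $R(\zeta)=R(\zeta')$ if and only if $\zeta'^2=\zeta^{\pm2}$, and $R(\zeta)=0$ if and only if $\zeta^2=\xi^{\pm1}$.

The fibers $x=\pm2$ are the unions of lines $(y\mp z)^2=\epsilon$. On $x=2$ the map $T$ translates $y$ by $\pm\sqrt\epsilon$. On $x=-2$ the map $T^2$ translates $y$ by $\pm2\sqrt\epsilon$.

\subsection{Weights}

\begin{definition}
A \emph{weight} is a $\Gamma$-invariant function $w\colon\bX\to\bF_p$ with finite support. It defines the invariant functional $\ell(f)=\sum_Pw(P)f(P)$ on $\cA$. For $\zeta\in k^\times\setminus\{\pm1\}$ put
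\[
 c_n=\ell(D_n(x)),\qquad
 m_j(\zeta)=\sum_{x(P)=\zeta+\zeta^{-1}}w(P)u(P)^j,\qquad
 s_n=\sum_{x(P)=2}w(P)y(P)^n,
\]
where $u$ is taken with $\lambda=\zeta$. The \emph{level} of $w$ is the least $j\ge1$ such that $m_j(\zeta)\ne0$ for some $\zeta$, or $\infty$ if there is none.
\end{definition}

Invariance under $T$ gives $m_j(\zeta)=0$ unless $\zeta\in\mu_j^\circ$. Since $w$ takes values in $\bF_p$, we have $c_{pn}=c_n^p$.

Let $\cK$ be the space of weights $w$ such that $w(P)$ depends only on the isomorphism class of $G_P$. All orbits are finite, so Theorem~\ref{thm:orbits} says that every weight lies in $\cK$.

The group $G_P$ is dihedral, the Klein four-group included, exactly when two coordinates of $P$ vanish. These points form a single orbit. Let $w_\dih\in\cK$ be its indicator function.

\begin{lemma}\label{lem:infinite}
A weight of infinite level is a multiple of $w_\dih$.
\end{lemma}

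\begin{proof}
By Vandermonde's determinant, such a weight vanishes at all points with $x\ne\pm2$ and $(y,z)\ne(0,0)$. By cyclic symmetry, every coordinate of a nondihedral point $P$ of the support is $\pm2$. This is absurd for $p=2$. For odd $p$ it fails for one of the points $T^{2i}P$, on which $y$ takes $p$ values.
\end{proof}

\subsection{Standard weights}

\begin{lemma}\label{lem:standard}\leavevmode
\begin{enumerate}
\item For $w_\dih$ we have $m_j(\zeta)=0$ unless $\zeta^2=-1$. If $p$ is odd and $\kappa\ne0$, its level is $4$.
\item Let $\tau\in\bF_Q$ and $Q\ge4$. The indicator $w_Q$ of $\bX_\tau(\bF_Q)$ lies in $\cK$ and has level $Q-1$.
\item Let $\tau\in\bF_Q$ with $Q$ odd. Let $w_Q'$ be the sum of $w_\dih$ and the indicator of the set where $x^2,y^2,z^2\in\bF_Q$. Then $w_Q'$ lies in $\cK$ and has level $2(Q-1)$.
\item Let $e\in\{4,6,10\}$. There is a subspace $\cE\subset\cK$, of dimension three if $e=6$ and two otherwise, with the following property. If $w\in\cE$, if $d$ is even and prime to $p$, and if $m_d$ has no zero on $\mu_d^\circ$, then $d\le10$. If moreover $e\ne6$, then $d\le6$.
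\end{enumerate}
\end{lemma}

\begin{proof}
(a) The dihedral points with $x\ne0$ have $u=v=0$. For odd $p$ and $\kappa\ne0$, the four with $x=0$ have $u^4=\kappa^2/16$.

(b) A point $P$ is defined over $\bF_Q$ if and only if every element of $G_P$ has order $p$ or order dividing $(Q\pm1)/\gcd(2,Q-1)$. So $w_Q\in\cK$. If $\zeta^Q=\zeta$, then $m_j(\zeta)$ is the sum of $u^j$ over $u^{Q-1}=1$. If $\zeta^Q=\zeta^{-1}$, it is the sum over $u^{Q+1}=R(\zeta)$. This gives the level.

(c) Now the condition is that all orders are $p$ or divide $Q\pm1$. The points in question are those on which the $Q$-Frobenius acts by an even number of sign changes. They contribute the sum of $u^j$ over $u^{Q-1}=\pm1$ if $\zeta^Q=\pm\zeta$, and over $u^{Q+1}=\pm R(\zeta)$ if $\zeta^Q=\pm\zeta^{-1}$. For $\zeta^2=-1$ both sets occur, and they overlap in the dihedral points, which have weight two. This gives the level.

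(d) Here $p$ is odd. Let $\phi,\phi'$ be the roots of $t^2-t-1$. We use the following entries from the list of points with polyhedral group \cite[\S11]{MW13}, \cite{DM00}.
\[
\begin{array}{c|c|c|c|l}
 e&\tau&G_P&\text{a point}&\text{possible coordinates}\\\hline
 4&0&A_4&(1,1,0)&0,\pm1\\
 6&1&S_4&(\sqrt2,1,0)&0,\pm1,\pm\sqrt2\\
 6&1&A_5&(\phi,1,1)&0,\pm1,\pm\phi,\pm\phi'\\
 10&\phi&A_5&(\phi,1,0)&0,\pm1,\pm\phi
\end{array}
\]
Let $\cE$ be spanned by $w_\dih$ and the indicators of the sets of points with these groups. By (a), the last column must contain $\zeta+\zeta^{-1}$ for every $\zeta\in\mu_d^\circ$. This bounds $d$ as stated.
\end{proof}

\section{A residue formula for the power sums}\label{sec:residue}

\subsection{Expansion in traces of simple curves}

For a primitive class $\gamma\in\bZ^2/\pm1$, let $t_\gamma\in\cA$ be the trace of the simple closed curve in that class. Thus $x$, $y$, $z$ and $yz-x$ belong to $\gamma_0:=(1,0)$, $(0,1)$, $(1,1)$ and $(1,2)$. Every class other than $\gamma_0$ is $(a,b)$ with $b\ge1$. It is represented by a word $\alpha^{a_1}\beta\cdots\alpha^{a_b}\beta$ with $\sum a_i=a$.

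Substitute $v=R/u$ in \eqref{eq:coords}. Then $t_{(a,b)}$ becomes a Laurent polynomial in $u$ with top term $\lambda^au^b$, in which all exponents have the parity of $b$. Let $\eta_\gamma=\lambda^au^b+\cdots$ be the Laurent series in $u^{-1}$ with $\eta_\gamma+\eta_\gamma^{-1}=t_\gamma$, and put $\eta_{\gamma_0}=\lambda$. All coefficients lie in $\bZ[\tau,\lambda^{\pm1},(\lambda^2-1)^{-1}]$. Applying the twist gives
\begin{equation}\label{eq:twist}
 \eta_{(a+mb,b)}(\lambda,u)=\eta_{(a,b)}(\lambda,\lambda^mu).
\end{equation}

We write $[f]_j$ for the coefficient of $u^j$ in $f$. We write $\CT_\infty(f)$ and $\CT_0(f)$ for the constant terms of the expansions of $[f]_0$ at $\lambda=\infty$ and $\lambda=0$.

The functions $1$ and $D_n(t_\gamma)$ form the well-known bracelets basis of $\cA$; see \cite{Bou20}. Reading off coefficients as constant terms is familiar from the theory of theta functions \cite{GHKK}. We give a direct proof of the version we need.

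\begin{lemma}\label{lem:expansion}
Over any base ring, every $f\in\cA$ is the finite sum
\[
 f=\CT_\infty(f)+\sum_\gamma\sum_{n\ge1}\CT_\infty(f\eta_\gamma^{-n})\,D_n(t_\gamma).
\]
For $\gamma\ne\gamma_0$ we also have $\CT_0(f\eta_\gamma^{-n})=\CT_\infty(f\eta_\gamma^{-n})$.
\end{lemma}

\begin{proof}
We may work over $\bZ[\tau]$ with $\tau$ an indeterminate.

\emph{Spanning.} The monomials in $x,y,z$ not divisible by $xyz$ form a basis of $\cA$, and reduction to this basis does not raise degrees. For a basis $\gamma,\gamma'$ of $\bZ^2$ we have $t_{\gamma+\gamma'}=t_\gamma t_{\gamma'}-t_{\gamma-\gamma'}$. Start from $t_{(-1,1)}=xy-z$. Induction along the Farey tree shows that, for $a,b\ge0$, the function $t_{(-a,b)}$ is $x^ay^b$ plus terms of lower degree. So $D_n(t_{(-a,b)})$ has top term $x^{na}y^{nb}$. By cyclic symmetry, $1$ and the $D_n(t_\gamma)$ span $\cA$.

\emph{Invariance of constant terms.} On the field $\bQ(\tau,\lambda)((u^{-1}))$ put $\partial_1=\lambda\,\partial/\partial\lambda$, $\partial_2=u\,\partial/\partial u$ and $\{f,h\}=\partial_1f\,\partial_2h-\partial_2f\,\partial_1h$. Let $\CT$ be $\CT_\infty$ or $\CT_0$. It kills
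\[
 \{f,h\}/h=\partial_1(f\,\partial_2h/h)-\partial_2(f\,\partial_1h/h).
\]
On $\cA$ the bracket is given by $\{x,y\}=2z-xy$ and its cyclic permutations, and it is preserved by $\Gamma$.

Let $g\in\Gamma$ carry $x$ to $t_\gamma$, with $\gamma\ne\gamma_0$. It extends to a bracket-preserving embedding of $\bQ(\tau,\lambda,u)$ in our field, sending $\lambda$ to $\eta=\eta_\gamma$ and $u$ to some $u'$. Then $\{\eta,u'\}=\eta u'$. So for every rational function $h$, $\CT$ kills
\[
 i\,h(\eta)u'^i=\{\eta,h(\eta)u'^i\}/\eta\qquad\text{and}\qquad n\eta^n=\{\eta^n,u'\}/u'.
\]
It also kills $h(\eta)$ if $h(\infty)=0$, because $h(\eta)$ then involves only negative powers of $u$. Hence
\[
 \CT\bigl(g(f)\eta_\gamma^{-n}\bigr)=\CT_\infty(f\lambda^{-n})\qquad(f\in\cA,\ n\ge0).
\]
This proves the last assertion of the lemma. For $\CT_\infty$ the same identity is clear when $g$ fixes $x$.

\emph{Coefficients.} It follows that $\CT_\infty(D_m(t_{\gamma'})\eta_\gamma^{-n})$ depends only on the $\Gamma$-orbit of the pair $(\gamma',\gamma)$. So we may take $\gamma'=\gamma_0$. For $m\ge1$ and $n\ge0$ the value is then $1$ if $(\gamma,n)=(\gamma_0,m)$ and $0$ otherwise. Also $\CT_\infty(\eta_\gamma^{-n})=0$ for $n\ge1$. So the formula holds on a spanning set.
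\end{proof}

\begin{corollary}\label{cor:radon}
A weight is determined by its sums over the fibers of $x$.
\end{corollary}

\begin{proof}
These sums determine $\ell(1)$ and $c_n=\ell(D_n(t_\gamma))$, and hence $\ell$.
\end{proof}

\subsection{The semisimple fibers}

Let $\ell$ be any invariant functional on $\cA$, over any algebraically closed field. Put
\[
 C(\eta)=\sum_{n\ge1}c_n\eta^{-n},\qquad S=\ell(1)+C(\lambda),\qquad
 F_j(\lambda)=\sum_{\substack{0\le a<b\\ \gcd(a,b)=1}}\bigl[C(\eta_{(a,b)})\bigr]_{-j}.
\]
Only the terms with $b\le j$ contribute. So $F_j$ is a rational function, linear in $c_1,\dots,c_j$, with poles at most at $0,\pm1,\infty$. We claim that for $f\in\cA$
\begin{equation}\label{eq:master}
 \ell(f)=\CT_\infty([f]_0S)+(\CT_\infty-\CT_0)(\Omega_f),\qquad
 \Omega_f=\sum_{j\ge1}[f]_j\,F_j\,\frac{\lambda^j}{\lambda^j-1}.
\end{equation}
Indeed, Lemma~\ref{lem:expansion} gives $\ell(f)=\CT_\infty(fS)+\sum_{\gamma\ne\gamma_0}\CT(fC(\eta_\gamma))$. Write $\gamma=(a+mb,b)$ with $0\le a<b$. Use $\CT_\infty$ for $m\ge0$ and $\CT_0$ for $m<0$. By \eqref{eq:twist} the two sums over $m$ are geometric series in $\lambda^{-j}$ and $\lambda^j$, and summing them gives \eqref{eq:master}.

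Now let $g$ be a Laurent polynomial divisible by a high power of $\lambda^2-1$. Since $(\lambda-\lambda^{-1})u=z-\lambda^{-1}y$, the function $g(\lambda)u^j+g(\lambda^{-1})v^j$ lies in $\cA$ and vanishes on $x=\pm2$. By \eqref{eq:master} and the residue theorem,
\begin{equation}\label{eq:residue}
 \ell\bigl(g(\lambda)u^j+g(\lambda^{-1})v^j\bigr)
 =\sum_{\zeta^j=1,\ \zeta\ne\pm1}\Res_\zeta\frac{gF_j\,\lambda^{j-1}d\lambda}{\lambda^j-1}.
\end{equation}

\begin{proposition}[Residue formula]\label{prop:residue}
For a weight and $\zeta\in\mu_j^\circ$, the form $F_j\lambda^{j-1}d\lambda/(\lambda^j-1)$ has at most a simple pole at $\zeta$, with residue $m_j(\zeta)$. In particular $F_j(\zeta)=j\,m_j(\zeta)$. If $Q\mid j$, then $F_j$ vanishes at $\zeta$ to order at least $Q-1$.
\end{proposition}

\begin{proof}
The left side of \eqref{eq:residue} is $\sum_\zeta g(\zeta)m_j(\zeta)$, and the jets of $g$ at the points of $\mu_j^\circ$ can be prescribed freely.
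\end{proof}

We need $F_j$ only for small $j$. Suppose that $C$ begins with $c\,\eta^{-d}$. Write $C=\sum_{n\ge d}\tc_n(\eta+\eta^{-1})^{-n}$, so that $\tc_d=c$. The class $(0,1)$ has trace $u+R/u$, and it contributes to $F_j$ the polynomial
\begin{equation}\label{eq:Pj}
 P_j(R)=\sum_{m\ge0}\binom{2m-j}{m}\tc_{j-2m}R^m .
\end{equation}
In particular $P_j(1)=c_j$, $P_d=c$ and $P_{d+2}=\tc_{d+2}-dcR$. The class $(1,2)$ has trace $\lambda u^2+x(R-1)+R^2/(\lambda u^2)$. A class $(a,b)$ contributes nothing for $j<bd$. Therefore
\begin{equation}\label{eq:Fj}
\begin{aligned}
 F_j&=P_j(R)\quad(j<2d),\qquad F_{2d}=P_{2d}(R)+c\lambda^{-d},\\
 F_{2d+2}&=P_{2d+2}(R)+\lambda^{-d-1}\bigl(c_{d+1}-dc\,x(R-1)\bigr)\quad(d\ge3).
\end{aligned}
\end{equation}

\subsection{The unipotent fiber}

Let $p$ be odd. For a weight and $f\in\cA$, consider the rational function
\[
 S_f(\lambda)=\sum_Pw(P)f(P)\frac{\lambda-\lambda^{-1}}{\lambda+\lambda^{-1}-x(P)}
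 =\ell(f)+\sum_{m\ge1}\ell(fD_m(x))\lambda^{-m}.
\]
In particular $S=S_1$ is rational, and $S(\lambda^{-1})=-S(\lambda)$.

\begin{proposition}\label{prop:unipotent}
For a weight and $n\ge0$, the function
\[
 H_n=[y^n]_0\,S+\sum_{j\ge1}[y^n]_j\,\frac{\lambda^jF_j(\lambda)+F_j(\lambda^{-1})}{\lambda^j-1}
\]
has at most a simple pole at $\lambda=1$, with residue $2s_n$. If $s_n=0$, then $H_n(1)=0$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:master} to $f=D_m(x)y^n$. It gives $\CT_\infty\bigl((\lambda^m+\lambda^{-m})(S_{y^n}-H_n)\bigr)=0$ for all $m$. So the expansion of $S_{y^n}-H_n$ at infinity terminates, and this difference is a Laurent polynomial. The first assertion is clear for $S_{y^n}$. The second follows from $H_n(\lambda^{-1})=-H_n(\lambda)$.
\end{proof}

Here $[y^n]_0$ is $\binom n{n/2}R^{n/2}$ for even $n$ and $0$ for odd $n$. By \S\ref{ss:coords}, the function $\sum_{x(P)=2}w(P)/(Y-y(P))$ is invariant under $Y\mapsto Y+\sqrt\epsilon$. Therefore
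\begin{equation}\label{eq:wp}
 K(Y):=\sum_{n\ge0}s_nY^{-n-1}\ \text{ is a power series in }\wp^{-1},\qquad \wp=Y^p-\epsilon^{(p-1)/2}Y.
\end{equation}

\subsection{The area series}

In characteristic zero, integration over the real sphere gives an invariant functional with no residues at all. We will have to tell weights apart from it. Put
\[
 C_{\rm ar}(\eta)=\sum_{n\ge1}\frac{\xi^n-\xi^{-n}}{n(\xi-\xi^{-1})}\,\eta^{-2n}\in\bQ[\tau][[\eta^{-1}]].
\]

\begin{lemma}\label{lem:area}
Let $p$ be odd and let $j<2p$ be even. The function $F_j$ formed from $C_{\rm ar}$ is $p$-integral, and its reduction vanishes on $\mu_j^\circ$.
\end{lemma}

\begin{proof}
Integrality is clear. Take $\tau=2\cos2\pi\theta$ with $0<\theta<\frac12$. The characters of $\mathrm{SU}(2)$-representations form the $\Gamma$-stable sphere
\[
 \lambda=\exp(i\varphi),\qquad\pi\theta\le\varphi\le\pi-\pi\theta,\qquad v=\bar u .
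\]
The measure $d\varphi\,d\arg u$ is the Liouville measure of the bracket above, so it is invariant; compare \cite{Gol97}. The integral of $D_n(x)$ vanishes for odd $n$, and that of $D_{2n}(x)$ is $-4\pi\sin(2\pi n\theta)/n$. So integration is a functional whose series is a nonzero multiple of $C_{\rm ar}$.

For this functional the left side of \eqref{eq:residue} is zero. Hence $F_j$ vanishes at the complex $j$th roots of unity other than $\pm1$. This holds identically in $\tau$, and we reduce it modulo a prime above $p$.
\end{proof}

\section{The Galois action on cusps}\label{sec:galois}

\subsection{Rationality of the power sums}

Put $\alpha'=\beta\alpha\beta^{-1}$ and $\Pi_0=\langle\alpha,\alpha'\rangle$. Pinching $\alpha$ identifies $\Pi_0$ with the fundamental group of $U=\bP^1\setminus\{0,1,\infty\}$. The loops around $0$, $\infty$ and $1$ are $\alpha$, $\alpha'^{-1}$ and $[\alpha,\beta]^{-1}$.

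\begin{proposition}[The punctured Tate curve]\label{prop:tate}
For every $\sigma\in\Gal(\Qbar/\bQ)$ there is an automorphism $\sigma_*$ of $\widehat\Pi$ whose class normalizes the closure of $\Gamma$ in $\Out(\widehat\Pi)$. It preserves $\widehat\Pi_0$, and acts there as $\sigma$ acts on $\pi_1(U_{\Qbar})$ at the tangential base point $\overrightarrow{0\infty}$.
\end{proposition}

\begin{proof}[Source]
Take the Galois action on the fundamental group of the punctured Tate curve. It normalizes the closure of $\Gamma$ because it comes from a section of $\pi_1(\mathcal M_{1,1/\bQ})\to\Gal(\Qbar/\bQ)$. Its restriction to $\widehat\Pi_0$ is computed in \cite[\S3]{Nak99}, following \cite{IN97}. The base point there lies at the puncture. Moving it changes the action by an inner automorphism of $\widehat\Pi_0$.
\end{proof}

Let $\chi=\chi(\sigma)$ be the cyclotomic character. Then $\sigma_*\alpha=\alpha^\chi$ and $\sigma_*\alpha'=f\alpha'^\chi f^{-1}$, where $f\in[\widehat\Pi_0,\widehat\Pi_0]$ is the cocycle of the straight path from $\overrightarrow{0\infty}$ to $\overrightarrow{\infty0}$. Moreover $\sigma_*[\alpha,\beta]$ is conjugate to $[\alpha,\beta]^\chi$. The centralizer of $\alpha$ is $\alpha^{\widehat\bZ}$, so $\sigma_*\beta\in f\beta\alpha^{\widehat\bZ}$. After composing with a profinite power of the twist we may assume that
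\[
 \sigma_*\alpha=\alpha^\chi,\qquad\sigma_*\beta=f\beta .
\]

Fix $q$ such that $\bX_\tau(\bF_q)$ contains the supports of the weights under consideration. Put $N=2(q^2-1)$ for odd $p$, and $N=q^2-1$ for $p=2$. For a point $P\in\bX_\tau(\bF_q)$ with representation $\rho$, let $P^\sigma$ be the character of $\rho\circ\sigma_*$.

\begin{lemma}\label{lem:scalar}
Let $\chi\equiv Q\pmod N$ with $Q\in\{1,p\}$, and let $\zeta\ne\pm1$ satisfy $\zeta+\zeta^{-1}\in\bF_q$. There is a scalar $J_\sigma(\zeta)$ such that $u(P^\sigma)=J_\sigma(\zeta)u(P)$ for all $P\in\bX_\tau(\bF_q)$ with $x(P)=\zeta+\zeta^{-1}$. Here $u(P^\sigma)$ is taken with $\lambda=\zeta^Q$. Moreover
\[
 m_j(\zeta)^Q=J_\sigma(\zeta)^j\,m_j(\zeta).
\]
\end{lemma}

\begin{proof}
Let $E$ and $E'=BEB^{-1}$ be the projectors onto the $\zeta$-eigenlines of $A=\rho(\alpha)$ and $A'=\rho(\alpha')$. Then $u=\tr EB$ and $\tr EE'=R(\zeta)$. By Cayley--Hamilton,
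\[
 EE'+E'E=E+E'+R(\zeta)-1 .
\]
Replace $f$ by a word in $\alpha,\alpha'$ with the same image under all the representations concerned. Then $\rho(f)$ is a combination of $1,E,E',EE'$ with coefficients independent of $P$. Hence $E\rho(f)E'=J\,EE'$ with $J$ independent of $P$, and
\[
 u(P^\sigma)=\tr(E\rho(f)B)=\tr(E\rho(f)E'B)=J\tr(EE'B)=Ju(P).
\]

The point $P^\sigma$ has first coordinate $x(P)^Q$ and commutator trace $\tau^Q$. Compose $P\mapsto P^\sigma$ with the inverse of the $Q$th power map. We get a permutation of $\bX_\tau(\bF_q)$ that preserves $x$ and permutes the orbits. By Corollary~\ref{cor:radon} it preserves every weight. It sends $u$ to $(Ju)^{1/Q}$, which gives the last formula.
\end{proof}

\begin{corollary}\label{cor:rational}
Fix $j$ and $\zeta$.
\begin{enumerate}
\item The values $m_j(\zeta)$ of all weights lie in one $\bF_p$-line of $k$.
\item If $R(\zeta)\ne0$, then $m_j(\zeta)m_j(\zeta^{-1})/R(\zeta)^j\in\bF_p$.
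\end{enumerate}
\end{corollary}

\begin{proof}
Take $Q=p$. The equation $m^p=J^jm$ has at most $p$ solutions, which gives (a). The relation $uv=R$ gives $J_\sigma(\zeta)J_\sigma(\zeta^{-1})=R(\zeta)^{p-1}$, which gives (b).
\end{proof}

\subsection{Jacobi sums}

In the rest of this section $p\ge5$. A \emph{choice of angles} is an isomorphism $\iota\colon\mu_N(k)\to\frac1N\bZ/\bZ$. Given $\zeta$, put $\omega=\iota(\zeta^2)$ and $\theta=\iota(\xi)$. Define the periodic sequence of \emph{digits}
\[
 n_i=\langle p^i(\omega+\theta)\rangle+\langle p^i(\omega-\theta)\rangle-2\langle p^i\omega\rangle
 =\begin{cases}1&\text{if }\langle p^i\omega\rangle<\|p^i\theta\|,\\
 -1&\text{if }\langle p^i\omega\rangle\ge1-\|p^i\theta\|,\\
 0&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop:jacobi}
If $m_j(\zeta)\ne0$ for some weight, then for every choice of angles
\[
 j\sum_{i\ge0}n_ip^{-i-1}\in\bZ .
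\]
\end{proposition}

\begin{proof}
Put $\nu=\zeta^2$ and $L=\bQ(\mu_N)$. Fix a prime $\fp\mid p$ of $L$, and use it to identify $\mu_N(L)$ with $\mu_N(k)$. Let $\fr\nmid pN$ be a prime of $L$ and let $\sigma\in\Gal(\Qbar/L)$ be a Frobenius element at $\fr$. By Lemma~\ref{lem:scalar}, $J_\sigma(\zeta)^j=1$.

For $\delta\in\mu_{q^2-1}$, let $\cL_\delta$ be the Kummer sheaf on $\mathbb G_m$ over $\bF_\fr$ with monodromy $\delta$ at $0$. Its character is a power of the $N$th power residue symbol, and is trivial on $-1$ by the choice of $N$. Let $g(\delta)$ be the negative of its Gauss sum, so that $g(1)=1$. We claim that
\begin{equation}\label{eq:gauss}
 J_\sigma(\zeta)^{\pm1}\equiv\mathcal J(\fr):=\frac{g(\nu\xi)\,g(\nu\xi^{-1})}{g(\nu)^2}\pmod\fp,
\end{equation}
possibly after inverting all three arguments. These two ambiguities do not depend on $\fr$. They do not affect the conclusion, which concerns all choices of angles.

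\emph{The case $R(\zeta)\ne0$.} Here $\tr[A,A']-2=\epsilon(\kappa-x^2)\ne0$, so $\rho|_{\Pi_0}$ is irreducible and is determined by its local traces. Let $\cH$ be the $\Qbar_p$-adic hypergeometric sheaf on $\mathbb G_m$ with characters $\zeta,\zeta^{-1}$ at $0$ and $\zeta\xi,\zeta^{-1}\xi$ at $\infty$. These pairs are disjoint. By \cite[\S8.2 and Theorem~8.4.2]{Kat90}, $\cH$ is tame and lisse of rank two on $U$, with a pseudoreflection at $1$. Moreover $H^1_c(\mathbb G_m,\cH\otimes\cL_\delta)$ is a line, on which Frobenius acts by
\[
 g(\delta\zeta)\,g(\delta\zeta^{-1})\,g(\delta^{-1}\zeta^{-1}\xi^{-1})\,g(\delta^{-1}\zeta\xi^{-1}).
\]
The inertia invariants of $\cH\otimes\cL_\delta$ at $0$ and at $\infty$ inject into this line. Take $\delta=\zeta^{-1}$, and then $\delta=(\zeta\xi)^{-1}$. We find that Frobenius acts on the $\zeta$-line of $\cH$ at $0$, and on the $\zeta\xi$-line at $\infty$, by
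\[
 a_0=g(\nu^{-1})g(\xi^{-1})g(\nu\xi^{-1}),\qquad a_\infty=g(\xi^{-1})g(\nu^{-1}\xi^{-1})g(\nu).
\]
Since $g(\delta)g(\delta^{-1})=|\bF_\fr|$ for $\delta\ne1$, we get $a_0/a_\infty=\mathcal J(\fr)$.

Twist $\cH$ by the pullback of $\cL_{\xi^{-1}}$ under $t\mapsto1-t$. This leaves $a_0$ and $a_\infty$ unchanged. The reduction of the twist modulo $\fp$ has the local traces of $\rho|_{\Pi_0}$. The image of $\rho$ has order prime to $\fr$. So, by specialization of the tame fundamental group, this reduction extends $\rho|_{\Pi_0}$ to the arithmetic fundamental group of $U_{\bF_\fr}$.

Let $Z_0$ and $Z_\infty$ be the images of $\sigma$ under the sections at the two tangential base points. They commute with $A$ and $A'$ respectively, and $\rho(f)=Z_0Z_\infty^{-1}$. Hence $E\rho(f)E'=(a_0/a_\infty)^{\pm1}EE'$, which is \eqref{eq:gauss}.

\emph{The case $R(\zeta)=0$.} Now $\xi=\nu^{\pm1}$ and $\mathcal J(\fr)=g(\nu^2)/g(\nu)^2$. Take a point with $u\ne0$ and $v=0$, and diagonalize $A$. Let $(u,b)$ be the first column of $B$. Then $A'$ is upper triangular, with diagonal $(\zeta^{-1},\zeta)$ and eigenvector $(u,b)$.

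So $\rho|_{\Pi_0}$ is an extension of characters. Its class lies in the line $H^1(U,\cL)$, where $\cL$ is the Kummer sheaf with monodromies $\nu,\nu^{-2},\nu$ at $0,1,\infty$. This class is a fixed nonzero multiple of $u/b$. The matrix $\rho(f)$ is upper unipotent, so $\sigma_*$ preserves $A$ and $b$ and multiplies $u$ by $J_\sigma(\zeta)$. Thus $J_\sigma(\zeta)^{\pm1}$ is the Frobenius eigenvalue on $H^1(U,\cL)$. For $\nu\ne-1$ this is the Jacobi sum $g(\nu)^2/g(\nu^2)$ or its conjugate. For $\nu=-1$ it is $|\bF_\fr|=g(\nu)^2/g(1)$. This proves \eqref{eq:gauss}.

\emph{Conclusion.} Extend $\mathcal J$ multiplicatively to the ideals prime to $pN$. Then $\mathcal J^j\equiv1\pmod\fp$ on all of them. By the theorem of Stickelberger and Weil \cite{Wei52}, there is a choice of angles such that
\[
 \mathcal J((\pi))=\prod_{a\in(\bZ/N)^\times}\sigma_a^{-1}(\pi)^{\langle a(\omega+\theta)\rangle+\langle a(\omega-\theta)\rangle-2\langle a\omega\rangle}
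 \qquad\text{for }\pi\equiv1\pmod{N^2}.
\]
Here $\sigma_a$ raises $N$th roots of unity to the power $a$. Fix $a$, and let $n_i$ be the digits of $(a\omega,a\theta)$. Let $p^r$ be the norm of $\fp$. Choose $\pi$ to be a primitive root modulo $\sigma_a\fp$, and $1$ modulo the other primes above $p$. Only the factors indexed by $ap^i$ survive modulo $\fp$. Their product is a primitive root raised to the power $\sum_{i<r}n_ip^{r-i}$. So $p^r-1$ divides $j\sum_{i<r}n_ip^{r-1-i}$, as required.
\end{proof}

\subsection{Admissible integers}

Call $j$ \emph{admissible} if $j\sum n_ip^{-i-1}\in\bZ$ for some periodic sequence $n_i\in\{0,\pm1\}$ with $n_0\ne0$.

\begin{lemma}\label{lem:admissible}\leavevmode
\begin{enumerate}
\item The following integers are not admissible: $Q-t$, for $Q\ge p$ and $3\le t\le p-2$; $3p-1$; $p+3$, for $p\ge7$; and $2p+4$, for $p\ne7$.
\item For $j=p+1$, a sequence as in the definition satisfies $n_{i+1}=-n_i$. For $(p,j)=(7,18)$ it is constant.
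\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $a_i=j\sum_{l\ge0}n_{i+l}p^{-l-1}$ are nonzero integers. They satisfy $|a_i|\le j/(p-1)$ and $a_{i+1}=pa_i-jn_i$. The following table shows multiplication by $p$ modulo $j$ on the allowed range.
\[
\begin{array}{l|l|l}
 j&\text{bound on }|a_i|&\text{multiplication by }p\\\hline
 p+1&1&1\mapsto-1\\
 p+3\ \ (p\ge7)&1&1\mapsto-3\\
 3p-1&3&1\mapsto p,\ \ 2\mapsto1-p,\ \ 3\mapsto1\\
 2p+4&2\ \ (3\text{ if }p=5,7)&1\mapsto p,\ \ 2\mapsto-4,\ \ 3\mapsto p-4
\end{array}
\]
This proves all assertions except the one on $j=Q-t$.

In that case write $Q=p^r$ and $h=\sum_{i<r}n_ip^{r-1-i}$. Then $a_r-th=Q(a_0-h)$. The left side has absolute value less than $Q$, so $a_r=th$. But $n_0\ne0$ gives $|th|>3Q(p-2)/(p(p-1))>Q/(p-1)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:digits}\leavevmode
\begin{enumerate}
\item The largest value $\theta_{\max}$ of $\|\theta\|$ is $\frac16$, $\frac14$, $\frac3{10}$ for $e=6,4,10$, and is at least $\frac13$ otherwise.
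\item Let $d\ge4$ be even, prime to $p$ and not admissible. If $m_d$ has no zero on $\mu_d^\circ$, then $2/d>\theta_{\max}$.
\item Let $\zeta^2$ have order $h$. If $h\ge6$, or if $h=5$ and $e\notin\{6,10\}$, then $n_0\ne0$ for some choice of angles.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $e>2$ the maximum is $\frac12-\frac1{2e}$, $\frac12-\frac1e$ or $\frac12-\frac2e$, according as $e$ is odd, $4\mid e$, or $e\equiv2\pmod4$.

(b) Choose angles with $\|\theta\|=\theta_{\max}$, and then $\zeta\in\mu_d^\circ$ with $\omega=-2/d$. If $2/d\le\theta_{\max}$, then $n_0=-1$. This contradicts Proposition~\ref{prop:jacobi}.

(c) Otherwise $\|a\theta\|<\|a\omega\|$ for all $a$ prime to $N$. This says that the parameters $\{\pm\omega/2\}$ and $\{\theta\pm\omega/2\}$ interlace after every Galois conjugation. The complex hypergeometric group with these parameters is then finite \cite[Theorem~4.8]{BH89}. It is irreducible and is generated by two elements of projective order $h\ge5$, so it is icosahedral. Hence $h=5$ and $e\in\{3,4,5,6,10\}$. The inequality fails for $e=3,4,5$.
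\end{proof}

\section{The level of a weight}\label{sec:levels}

This section proves the following proposition.

\begin{proposition}\label{prop:levels}
Let $w$ be a weight of finite level $d$. If $p=3$, $\kappa\ne0$ and $d>4$, assume that $c_2=0$. Then $p\nmid d$, the function $m_d$ is constant on $\mu_d^\circ$, and one of the following holds:
\begin{enumerate}
\item for some $Q$ with $\tau\in\bF_Q$, either $d=Q-1$, or $p$ is odd and $d=2(Q-1)$;
\item $d=4$ and $\kappa\ne0$;
\item $d=6$ and $e\in\{4,10\}$;
\item $d\in\{6,8,10\}$ and $e=6$.
\end{enumerate}
If $e=6$, then $8$ and $10$ are not both levels of weights.
\end{proposition}

\subsection{Characteristic two}

Let $p=2$. We compute $c_1=\ell(y)$ fiber by fiber. The fibers $x\ne0$ contribute nothing, and each $T$-orbit in $x=0$ contributes $\sqrt\tau$. So $c_1\in\bF_2\sqrt\tau$. The weight $w_\dih$ has $c_1=\sqrt\tau$, and all its $m_j$ vanish. After subtracting it if necessary, we have $c_1=0$.

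Since $c_{2n}=c_n^2$, the first nonzero coefficient $c$ of $C$ has odd index at least three. By Proposition~\ref{prop:residue} this index is $d$, and $m_d=c$ on $\mu_d^\circ$. The even part of $C$ is $C^2$, so $P_{2j}=P_j^2$. Also $P_{d+1}=c_{d+1}=0$. Thus \eqref{eq:Fj} reads
\[
 F_{2d}=c^2+c\lambda^{-d},\qquad F_{2d+2}=c\,\tau\lambda^{-d-1}/x .
\]
The second function must vanish on $\mu_{2d+2}^\circ$. So this set is empty, and $d+1$ is a power $Q$ of $2$. The first must vanish on $\mu_d^\circ$, so $c=1$. By Corollary~\ref{cor:rational}(b), $R(\zeta)^{Q-1}\in\{0,1\}$ for $\zeta\in\mu_d^\circ$. Hence $R(\zeta)\in\bF_Q$ and $\tau\in\bF_Q$. This proves the proposition for $p=2$.

\subsection{Normalization in odd characteristic}\label{ss:normal}

From now on $p$ is odd.

\begin{lemma}\label{lem:odd}
For every weight, $c_n=0$ for all odd $n$. Consequently finite levels are even.
\end{lemma}

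\begin{proof}
The four even sign changes of $(x,y,z)$ form a group normalized by $\Gamma$. Subtract from $w$ its average over this group. This kills the $c_n$ with $n$ even and keeps the others. Suppose that the new series begins with $c\,\eta^{-n}$, where $c\ne0$. Then $n$ is odd, and $p\nmid n$ because $c_{pr}=c_r^p$.

Proposition~\ref{prop:unipotent} gives $s_r=0$ for odd $r<n$, and $s_n=c/n$. So $K(Y)+K(-Y)$ begins with a nonzero multiple of $Y^{-n-1}$, and $p\mid n+1$ by \eqref{eq:wp}. Now \eqref{eq:Fj} gives $F_{2n+2}=c\lambda^{-n-1}x(R-1)$. This has a simple zero at $\sqrt{-1}\in\mu_{2n+2}^\circ$, whereas Proposition~\ref{prop:residue} requires order at least $p-1$. This contradiction proves the first assertion. By parity, $F_j=0$ for odd $j$.
\end{proof}

Let $C'$ consist of the terms $\eta^{-n}$ of $C-c_2C_{\rm ar}$ with $n<2p$. It has no term $\eta^{-2}$. By Lemma~\ref{lem:area}, for even $j<2p$ we may compute $F_j(\zeta)=j\,m_j(\zeta)$ from $C'$ instead of $C$. Hence $C'$ begins with $\eta^{-d}$ if $d<2p$, and $C'=0$ otherwise.

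\begin{lemma}\label{lem:c2}
Let $w$ be any weight of level greater than $p+1$. If $p\ge5$, then $\kappa c_2=0$. If $p=3$, then
\[
 -\kappa c_2=\sum_{x(P)=\pm2}w(P)y(P)^4\in\bF_3\,\epsilon^2,
\]
and this is zero unless $e\in\{4,10\}$.
\end{lemma}

\begin{proof}
We have $x^{p+1}=D_{p+1}(x)+D_{p-1}(x)$, and $C$ agrees with $c_2C_{\rm ar}$ through $\eta^{-p-1}$. So
\[
 \ell(x^{p+1})=2c_2\,\frac{(\xi^{1/2}-\xi^{-1/2})(\xi^{p/2}+\xi^{-p/2})}{\xi-\xi^{-1}}=2c_2\,\kappa^{(p-1)/2}.
\]
This equals $\ell(y^{p+1})$. Since $y^{p+1}=u^{p+1}+v^{p+1}+R(u^{p-1}+v^{p-1})$, each fiber $x\ne\pm2$ contributes zero. The fibers $x=\pm2$ contribute sums
\[
 \sum_{i\in\bF_p}(y+i\sqrt\epsilon)^{p+1}=\epsilon^{(p+1)/2}\sum_{i\in\bF_p}i^2 .
\]
These are $0$ for $p\ge5$ and $-\epsilon^2$ for $p=3$.

Let $p=3$, and let $s$ be the sum in the statement. The same computation gives $\ell(x^{12}y^4)=s$ and $\ell(x^4y^{12})=s^3$. The two are equal by symmetry, so $s\in\bF_3$. If $s\ne0$, then $\epsilon^2=\pm1$ and $\kappa\ne0$. This leaves $\tau=0$ and $\tau^2=\tau+1$, that is, $e=4$ and $e=10$.
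\end{proof}

A weight as in Proposition~\ref{prop:levels} is therefore of one of two kinds. In each case we replace $C$ by a series that begins with $\eta^{-d}$.

\emph{First kind: $\kappa c_2=0$.} If $c_2=0$, then $c_{2Q}=0$ for all $Q$, and we keep $C$ and $S$.

Otherwise $\kappa=0$, and the indicator of the origin is a weight. Let $S^0=1-2\lambda^{-2}+\cdots$ be its series. Subtract from $S$ a $k$-linear combination of the powers $(S^0)^Q$ with $1\le Q\le d$, chosen so that $c_{2Q}=0$ for these $Q$. We claim that Propositions~\ref{prop:residue} and~\ref{prop:unipotent} remain true, with the same $m_j$ and $s_n$.

Indeed, all $m_j$ and $s_n$ vanish for the origin. Write $F_j^0$ and $H_n^0$ for its functions. The series $(S^0)^Q$ contributes $(F^0_{j/Q})^Q$ to $F_j$ if $Q\mid j$, and nothing otherwise. This is divisible by $\lambda^j-1$ at the points of $\mu_j^\circ$. If $n=r+Qn'$ with $0\le r<Q$, the series contributes $[y^r]_0(H_{n'}^0)^Q$ to $H_n$. This vanishes at $1$, because $H^0_{n'}(1)=0$ and $[y^r]_0$ has a pole of order at most $r$.

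In both cases the first nonzero coefficient of $C$ has an even index $n\le d$ which is not twice a power of $p$. So $\mu_n^\circ$ is not empty, and $F_n$ is a nonzero constant. Proposition~\ref{prop:residue} gives $p\nmid n$ and $n=d$.

\emph{Second kind: $\kappa c_2\ne0$ and $d\le p+1$.} We replace $C$ by $C'$.

From now on $c$, $\tc_n$ and $P_j$ refer to the new series. For both kinds,
\begin{equation}\label{eq:mj}
 j\,m_j(\zeta)=P_j(R(\zeta))\qquad(\zeta\in\mu_j^\circ,\ j\text{ even},\ j<2d),
\end{equation}
with the further restriction $j<2p$ for the second kind. In particular $m_d=c/d$ is constant.

\subsection{Weights of the first kind}

\begin{lemma}\label{lem:first}
For a weight of the first kind, either $d\in\{Q-1,\,2(Q-1)\}$ for some $Q$, or $p\ge5$ and $d$ is $2p+2$, $3p-1$, or $Q-t$ with $3\le t\le p-2$.
\end{lemma}

\begin{proof}
For $n<d$ we have $H_n=[y^n]_0S$. If $s_n\ne0$, then $S$ has order exactly $n-1$ at $\lambda=1$. So there is at most one such $n$, and it satisfies $p\mid n+1$ by \eqref{eq:wp}. Hence the derivative of $K$ is $-(d+1)s_dY^{-d-2}+\cdots$. On the other hand, by \eqref{eq:wp} it is a series in the powers $\wp^{-r-1}$ with $p\nmid r$. Therefore
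\begin{equation}\label{eq:sd}
 s_d\ne0\quad\Longrightarrow\quad p\mid d+1,\ \text{ or }\ d+2=p(r+1)\text{ with }p\nmid r.
\end{equation}
Next,
\[
 H_d=\binom d{d/2}R^{d/2}S+c\,\frac{\lambda^d+1}{\lambda^d-1}.
\]
So if $s_d=0$, then $p\nmid\binom d{d/2}$ and $S$ has order exactly $d-1$ at $\lambda=1$. We now distinguish three cases.

\emph{Case 1: $p\nmid(d+1)(d+2)$.} Then $p\ge5$ and $s_d=0$. By Lucas's theorem, all base $p$ digits of $d/2$ are at most $(p-1)/2$. So $d=Ql-t$, where $Q\ge p$, $p\nmid l$, both $l$ and $t$ are odd, and $3\le t\le p-2$. If $l=1$ we are done, so let $l\ge3$.

We have $d/2=Q\frac{l-1}2+\frac{Q-t}2$. So the digits of $(l-1)/2$ are at most $(p-1)/2$, and the last one is smaller because $p\nmid l$. Hence $p$ divides neither $l+1$ nor $\binom{l+1}{(l+1)/2}$. Put $n=Q(l+1)$, so that $n-2Q<d<n<2d$. All exponents of $u$ in $y^n$ are multiples of $2Q$. Therefore
\[
 H_n=\binom{l+1}{(l+1)/2}R^{n/2}S+P_n(R)\,\frac{\lambda^n+1}{\lambda^n-1}.
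\]
At $\lambda=1$ the first term has a pole of order $n-d+1=Q+t+1$. The second term must cancel it, so $\deg P_n=(t+1)/2$. Thus $P_n(R)$ has $2(t+1)\le2(p-1)$ zeros as a function of $\lambda$. By Proposition~\ref{prop:residue} it has at least $(l-1)(Q-1)$. This forces $l=3$, $Q=p$ and $t=p-2$, that is, $d=2p+2$.

\emph{Case 2: $p\mid d+2$.} Write $d+2=Ql$ with $l$ even and prime to $p$. The polynomial $P_{d+2}$ has degree one, so $(l-2)(Q-1)\le4$. Hence $l=2$, or $(p,d)=(3,10)$. In the latter case $3\mid\binom{10}5$, so $s_{10}\ne0$, contrary to \eqref{eq:sd}.

\emph{Case 3: $p\mid d+1$.} Write $d+1=Ql$ with $l$ odd and prime to $p$. The values $p-1$ and $3p-1$ of $d$ are allowed, so assume that $d+1\ge5p$. In this case $j$ and $j'$ denote multiples of $2p$. Put
\[
 \Theta_j=\sum_{m=0}^{(p-1)/2}\binom{2m}m\tc_{j-2m}R^m .
\]
For $0\le r<p$ we have $[y^{r-pn}]_{-j}=[y^r]_0[y^{-pn}]_{-j}$. Hence $P_j=\sum_{j'\le j}\Theta_{j'}[y^{-j'}]_{-j}$.

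We show by induction that $P_j=\Theta_j$ for $j\le2d+2$, and that $\Theta_j=0$ for $j<2d+2$ unless $j$ is twice a power of $p$. Suppose that $j'<j$ and $\Theta_{j'}\ne0$. Then $j'\ge d+2$, and $j'$ is twice a power of $p$. So $y^{-j'}$ is a series in $u^{-j'}$. As $j<2j'$, it contributes nothing to $P_j$. Thus $P_j=\Theta_j$.

Now let $d<j<2d+2$, so that $F_j=\Theta_j$. Write $j=Q'l'$ with $p\nmid l'$, and suppose that $l'\ge4$. Since $j>4p$, the function $\Theta_j$ has at least $(l'-2)(Q'-1)>2(p-1)$ zeros. Its degree in $\lambda$ is at most $2(p-1)$, so it vanishes. This completes the induction.

By \eqref{eq:Fj}, $F_{2d+2}=\Theta_{2d+2}+c\lambda^{-Ql}x(R-1)$. At a point of $\mu_l^\circ$, the function $\lambda^{-Ql}-1$ vanishes to order $Q$. So $\Theta_{2d+2}+c\,x(R-1)$ vanishes to order at least $Q-1$ at these $l-1$ points. This function is nonzero, because its first term is even in $\lambda$ and its second is odd. Its degree is at most $2(p-1)$. Hence $(l-1)(Q-1)\le2(p-1)$, and $Ql\ge5p$ forces $l=1$.
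\end{proof}

\subsection{Excluding the remaining values}

Let $p\ge5$. For both kinds, $d$ is now one of
\begin{equation}\label{eq:list}
 Q-1,\quad2(Q-1),\quad Q-t\ \ (3\le t\le p-2),\quad3p-1,\quad p+1,\quad2p+2 .
\end{equation}

\begin{lemma}\label{lem:exclude}
For the last four values in \eqref{eq:list}, one of (b), (c), (d) of Proposition~\ref{prop:levels} holds.
\end{lemma}

\begin{proof}
If $d$ is $Q-t$ or $3p-1$, then $d$ is not admissible. So $2/d>\theta_{\max}$, and Lemma~\ref{lem:digits}(a) gives the claim.

Let $d=2p+2$, or let $d=p+1$ with $p\ge7$. Put $j=d+2$ and $h=j/2$, so that $h=5$ or $h\ge7$. The elements $\zeta^2$ of order $h$ give at least two values of $R$, and $P_j$ has degree one. So $m_j(\zeta)\ne0$ for one of them. By Proposition~\ref{prop:jacobi} and Lemmas~\ref{lem:admissible}(a) and~\ref{lem:digits}(c), we must have $p=7$, and one of two things happens.
\begin{itemize}
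\item We have $j=18$. For some choice of angles the digits are constant and nonzero. So $\langle\omega\rangle$, $\langle7\omega\rangle$ and $\langle49\omega\rangle$ lie in the same half of $[0,1]$. This is impossible, as they form a coset of $\frac13\bZ/\bZ$.
\item We have $d=8$ and $e\in\{6,10\}$. If $e=6$, then (d) holds. If $e=10$, take $\|\theta\|=\frac3{10}$ and $\zeta\in\mu_8^\circ$ with $\omega=\frac14$. Then $n_0=1$ and $n_1=0$, contrary to Lemma~\ref{lem:admissible}(b).
\end{itemize}

Finally let $(p,d)=(5,6)$. By Lemma~\ref{lem:first} the weight is of the second kind, so $e\ne2$. Suppose that $e\notin\{4,6\}$. Take $\|\theta\|\ge\frac13$ and $\omega=-\frac13$. Then $n_0=-1$, so the digits alternate by Lemma~\ref{lem:admissible}(b). The digit $n_1=1$ excludes $e=3$. Hence $\|5^i\theta\|>\frac13$ for all $i$, that is, $\|5^i(\theta-\frac12)\|<\frac16$. This fails at the first $i$ with $5^i\|\theta-\frac12\|\ge\frac16$.
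\end{proof}

\begin{lemma}\label{lem:810}
If $e=6$, then $8$ and $10$ are not both levels.
\end{lemma}

\begin{proof}
Here $p\ge5$ and $\epsilon=-1$. For $p=5,7$, the integer $10$ is not in the list \eqref{eq:list}.

Let $p=13$ and $d=10$. The two values of $R$ on $\mu_{10}^\circ$ are $(5\pm\sqrt5)/10$, and their ratio is $\phi^2$. By Corollary~\ref{cor:rational}(b), $\phi^{20}=6765\phi+4181$ lies in $\bF_{13}$. This is false, since $\phi\notin\bF_{13}$ and $13\nmid6765$.

Let $p=11$ or $p\ge17$, and let $d\in\{8,10\}$. Then $14$ is not admissible. So
\[
 P_{14}=-120\,\tc_8R^3+55\,\tc_{10}R^2+\cdots
\]
vanishes at the three values of $R$ on $\mu_{14}^\circ$. Their sum is $3+2\epsilon=1$, because $\sum_{i=1}^3\bigl(4\sin^2\frac{\pi i}7\bigr)^{-1}=2$. Hence $55\,\tc_{10}=120\,\tc_8$. This excludes $d=8$ for $p=11$, and $d=10$ for $p\ge17$.
\end{proof}

\subsection{The field generated by \texorpdfstring{$\tau$}{tau}}

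It remains to treat $d\in\{Q-1,2(Q-1)\}$, for any odd $p$. If $\kappa=0$ or $e\in\{4,6\}$, then $\tau\in\bF_p$ and (a) holds. If $\kappa\ne0$ and $d=4$, then (b) holds. If $(d,e)=(6,10)$, then (c) holds. The next lemma therefore completes the proof of Proposition~\ref{prop:levels}.

\begin{lemma}\label{lem:field}
If $d\in\{Q-1,2(Q-1)\}$, $d\ge6$ and $(d,e)\ne(6,10)$, then $\tau\in\bF_Q$.
\end{lemma}

\begin{proof}
Suppose that $\epsilon\notin\bF_Q$. Then $\kappa\ne0$ and $e\notin\{4,6\}$. If $s=(\zeta-\zeta^{-1})^2$ lies in $\bF_Q$, then $R(\zeta)\ne0$ and
\[
 R(\zeta)^{Q-1}=h(s),\qquad h(s):=\frac{s-\epsilon^Q}{s-\epsilon}.
\]
For even $j$ prime to $p$, the set $\mu_j^\circ$ gives $\lfloor j/4\rfloor$ values of $s$.

\emph{The case $d=Q-1$.} By Corollary~\ref{cor:rational}(b), $h(s)/c^2\in\bF_p$ for the values of $s$ coming from $\mu_d^\circ$. It suffices to find three values $s\in\bF_Q$ with this property. The M\"obius transformation $h/c^2$ is then defined over $\bF_Q$, and so is its pole $\epsilon$, a contradiction. This settles $Q\ge13$.

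For $Q\in\{7,9,11\}$, formula \eqref{eq:Pj} gives
\[
 P_{d+2}=cR+\tc_{d+2},\qquad P_{d+4}=-\tc_{d+2}R+\tc_{d+4}.
\]
The second polynomial has two distinct roots. For $Q=7,11$ this follows from Lemma~\ref{lem:digits}(c), since $d+4=p+3$ is not admissible. For $Q=9$, the weight has $c_2=0$. Then $P_{12}$ vanishes at $R(\sqrt{-1})\ne1$ by Proposition~\ref{prop:residue}, and $P_{12}(1)=c_{12}=c_4^3=0$. Hence $\tc_{d+2}=0$, and $m_{d+2}=cR$ on $\mu_{d+2}^\circ$. So $h(s)/c^2\in\bF_p$ also for the values coming from $\mu_{d+2}^\circ$. Altogether we have $(Q-1)/2\ge3$ values.

\emph{The case $d=2(Q-1)$.} Here $Q\ge5$ and $d>p+1$, so $c_2=0$. Let $\Lambda(a)$ be the sum of $w\,y^d$ over the fiber $x=a$. Since $p\mid\binom d{d/2}$, we have $\Lambda(\zeta+\zeta^{-1})=2c/d=-c$ for $\zeta\in\mu_d^\circ$. The other fibers with $a\ne\pm2$ give zero. Also $\sum_a\Lambda(a)=\ell(x^d)=c$. Every $a\ne0$ in the support of $\Lambda$ satisfies $a^d=1$. Therefore
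\[
 \ell(x^{pd}y^d)=c-\Lambda(0)=2c,\qquad\ell(x^dy^{pd})=(2c)^p .
\]
These are equal by symmetry, so $c\in\bF_p$.

Corollary~\ref{cor:rational}(b) now gives $h(s)^2\in\bF_p$ for $(Q-1)/2\ge2$ values of $s$. Two of the equations $h(s)(s-\epsilon)=s-\epsilon^Q$ show that $\epsilon\in\bF_{Q^2}$. Then $h(s)^{Q+1}=1$. Since also $h(s)^{2(Q-1)}=1$, we get $h(s)^4=1$. But $h$ is injective and omits $1$ on $\bF_Q$, so $Q\le7$.

For $Q=5$ only $h(s)=-1$ is possible, whereas two values are needed. For $Q=7$ the three values are $-1$ and $\pm\sqrt{-1}$. The identity $h(\epsilon+\epsilon^Q-s)=1/h(s)$ then puts the three values of $s$ in arithmetic progression. But $s+4\in\{0,1,3\}$, which is not a progression in $\bF_7$.
\end{proof}

\section{Collation}\label{sec:collation}

\subsection{Proof of Theorem~\ref{thm:orbits}}

We must show that every weight $w$ lies in $\cK$. We use the following consequence of Corollary~\ref{cor:rational}(a) and the constancy of $m_d$.
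\begin{itemize}
\item[$(*)$] If $w$ and $w'$ are as in Proposition~\ref{prop:levels} and have the same level, then $w-aw'$ has larger level for some $a\in\bF_p$.
\end{itemize}

\emph{Step 1: a reduction in characteristic three.} Let $p=3$ and $\kappa\ne0$. After subtracting a multiple of $w_\dih$, the level of $w$ exceeds $4$. If $c_2\ne0$, then $e\in\{4,10\}$ by Lemma~\ref{lem:c2}. By $(*)$ the space $\cE$ contains a nonzero weight $w_1$ of level greater than $4$. Its level is finite by Lemma~\ref{lem:infinite}.

If $w_1$ had $c_2=0$, then Proposition~\ref{prop:levels} and Lemma~\ref{lem:standard}(d) would make its level even, prime to $3$ and at most $6$. This is impossible. By Lemma~\ref{lem:c2}, we can therefore arrange $c_2=0$ by subtracting a multiple of $w_1$ from $w$.

The weights $w_Q$ and $w_Q'$ with $Q\ge9$ also have $c_2=0$ by Lemma~\ref{lem:c2}, since $\sum_{y\in\bF_Q}y^4=0$. In this case only these are subtracted below, so the hypothesis of Proposition~\ref{prop:levels} is preserved.

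\emph{Step 2: every level is attained in $\cK$.} In cases (a) and (b) of Proposition~\ref{prop:levels}, use $w_Q$, $w_Q'$ or $w_\dih$. In cases (c) and (d) we have $p\ge5$ and $\kappa\ne0$. Every nonzero weight then has finite level, and by $(*)$ the space $\cE$ attains $\dim\cE$ distinct levels.

For $e\in\{4,10\}$ these levels are $4$ and $6$, by Lemma~\ref{lem:standard}(d). For $e=6$ they are three of the integers $4,6,8,10$. By Lemma~\ref{lem:810}, the fourth is not a level.

\emph{Step 3: induction on the level.} Choose an even power $q$ of $p$ such that $\bX_\tau(\bF_q)$ contains the supports of $w$ and $w_\dih$, and those of the weights in $\cE$ if it is defined. Suppose that $w$ has finite level $d$. Then $m_d(\zeta)\ne0$ for a primitive $d$th root of unity $\zeta$. So $\zeta+\zeta^{-1}\in\bF_q$, and $d$ divides $q-1$ or $q+1$.

In case (a) it divides $q-1$. Indeed $Q-1\mid q+1$ forces $Q\le4$ and $d\in\{3,4\}$, and these do not divide $q+1$ when $q$ is a square. So $\bF_q$ contains $\bF_p(\zeta)$, which is $\bF_Q$ for $d=Q-1$ and $\bF_{Q^2}$ for $d=2(Q-1)$.

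In all cases, then, the weight of level $d$ from Step~2 is supported in $\bX_\tau(\bF_q)$. Subtracting a multiple of it raises the level of $w$. Finite levels are at most $q+1$, so after finitely many subtractions the level is infinite. By Lemma~\ref{lem:infinite}, $w\in\cK$. \qed

\subsection{Proof of Theorem~\ref{thm:components} and Corollary~\ref{cor:MW}}

A generating pair of $\SL_2(\bF_q)$ has $\tau\ne2$ and $G_P\cong\PSL_2(\bF_q)$. So Theorem~\ref{thm:orbits} gives Corollary~\ref{cor:MW}(a).

Generating pairs of $\PSL_2(\bF_q)$ lift to generating pairs of $\SL_2(\bF_q)$. The automorphisms of either group are generated by $\GL_2(\bF_q)$-conjugation, which fixes trace triples, and by field automorphisms. This gives the first assertion of Theorem~\ref{thm:components}, and Corollary~\ref{cor:MW}(b). Martin proved, for every prime power $q$, that statement (a) of the corollary implies statement (c) \cite[Theorem~1.5]{Mar25}.

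Finally let $q=p\ge5$, and let $\psi$ be the Legendre symbol. The fiber $x=a$ of $\bX_\tau(\bF_p)$ has $p-\psi(a^2-4)$ points, plus a correction $p\,\psi(\epsilon)$ when $a^2\in\{4,\kappa\}$. Summing over $a$ gives
\[
 |\bX_\tau(\bF_p)|=p^2+\psi(\epsilon)\bigl(3+\psi(\kappa)\bigr)p+1 .
\]
At most $6+36+72=114$ of these points fail to come from generating pairs \cite[\S11]{MW13}, \cite[\S1.3]{Che26}. The others form one orbit, on which the four even sign changes act freely. The degree $d_X$ is the number of sign classes in this orbit \cite[Lemma~2.1]{Che26}. This gives the formula. \qed

\begin{thebibliography}{GHKK18}

\bibitem[And89]{And89} G.~W. Anderson, \emph{The hyperadelic gamma function}, Invent. Math. \textbf{95} (1989), 63--131.

\bibitem[BH89]{BH89} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

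\bibitem[BGS26]{BGS} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Strong approximation and Diophantine properties of Markoff triples}, J. Amer. Math. Soc. \textbf{39} (2026), 177--204.

\bibitem[Bou20]{Bou20} P.~Bousseau, \emph{Strong positivity for the skein algebras of the $4$-punctured sphere and of the $1$-punctured torus}, arXiv:2009.02266.

\bibitem[Che24]{Che24} W.~Y. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. \textbf{199} (2024), 301--443.

\bibitem[Che26]{Che26} W.~Y. Chen, \emph{Stable reduction and large Nielsen orbits on generalized Markoff surfaces}, arXiv:2610.16407.

\bibitem[DM00]{DM00} B.~Dubrovin and M.~Mazzocco, \emph{Monodromy of certain Painlev\'e-VI transcendents and reflection groups}, Invent. Math. \textbf{141} (2000), 55--147.

\bibitem[Gol97]{Gol97} W.~M. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997), 475--507.

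\bibitem[GHKK18]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.

\bibitem[Iha86]{Iha86} Y.~Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. \textbf{123} (1986), 43--106.

\bibitem[IN97]{IN97} Y.~Ihara and H.~Nakamura, \emph{On deformation of maximally degenerate stable marked curves and Oda's problem}, J. Reine Angew. Math. \textbf{487} (1997), 125--151.

\bibitem[Jab26]{Jab26} E.~Jabara, \emph{Connectivity of Markoff graphs modulo primes}, arXiv:2612.36937.

\bibitem[Jia26]{Jia26} M.~Jiang, \emph{An explicit uniform connectivity bound for generalized Markoff graphs}, arXiv:2611.24452.

\bibitem[Jim82]{Jim82} M.~Jimbo, \emph{Monodromy problem and the boundary condition for some Painlev\'e equations}, Publ. Res. Inst. Math. Sci. \textbf{18} (1982), 1137--1161.

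\bibitem[Kat90]{Kat90} N.~M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem[KN26]{KN26} N.~Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

\bibitem[Mar25]{Mar25} D.~E. Martin, \emph{Markoff triples and Nielsen equivalence in $\SL_2(\bF_p)$}, arXiv:2510.07577.

\bibitem[MW13]{MW13} D.~McCullough and M.~Wanderley, \emph{Nielsen equivalence of generating pairs of $\SL(2,q)$}, Glasg. Math. J. \textbf{55} (2013), 481--509.

\bibitem[Nak99]{Nak99} H.~Nakamura, \emph{Tangential base points and Eisenstein power series}, in: Aspects of Galois theory, London Math. Soc. Lecture Note Ser. 256, Cambridge Univ. Press, 1999, 202--217.

\bibitem[Wei52]{Wei52} A.~Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

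\end{thebibliography}

\end{document}
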